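\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Generic regularity for non-convex planar domains]{Generic regularity for optimal transport maps of non-convex planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal transport map from an arbitrary smooth planar domain to a generic convex one is smooth up to the boundary outside a finite set, that its potential is in $W^{2,\,p}$ for all $p<5/2$, and that the singular set of its inverse is a finite union of trees with smooth edges. The exponent is sharp for every domain with a hole.
\end{abstract}
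\maketitle

\section{Introduction}
Most of the regularity theory of optimal transport assumes that the domains are convex. If one of them is not, the map from the non-convex domain can have unbounded derivatives at the boundary, and the inverse map can be discontinuous. Mooney and Rakshit \cite{MR} found the worst rate of blow-up for convex planar domains with uniformly convex holes removed. They asked what happens for arbitrary smooth domains, and what the fine structure of the set of discontinuities is. In this paper we answer both questions for generic data.

Fix a bounded connected open set $\Omega_1\subset\R^2$ of unit area with $C^\infty$ boundary. Let $\mathcal K$ be the class of smooth uniformly convex domains of unit area. For $\Omega_2\in\mathcal K$, the optimal transport map from $\Omega_1$ to $\Omega_2$ is the gradient of a convex function $u\in C^1(\R^2)$ with
\begin{equation}\label{MA}
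\det D^2u=\chi_{\Omega_1},\qquad \nabla u(\R^2)=\overline{\Omega_2},
\end{equation}
see \cite{C1}. The inverse map is $\nabla u^*$, where $u^*$ is the Legendre transform. It is analytic away from the \emph{singular set}
$$\Sigma=\Omega_2\cap\nabla u(\partial\Omega_1),$$
which is the closure in $\Omega_2$ of its set of discontinuities. We prove:

\begin{thm}\label{Main}
There is a set $\mathcal G\subset\mathcal K$, open for the Hausdorff distance and dense in the $C^\infty$ topology, such that the following hold for $\Omega_2\in\mathcal G$.
\begin{enumerate}
\item[(i)] The potential $u$ is smooth up to $\partial\Omega_1$ outside a finite set, and $u\in W^{2,\,p}(\Omega_1)$ for all $p<5/2$.
\item[(ii)] The set $\overline\Sigma$ is a finite union of finite trees. The edges are $C^\infty$ curves that are $C^1$ up to their endpoints, and $\nabla u^*$ extends smoothly to each open edge from either side. At a vertex in $\Omega_2$, either a single edge ends (a \emph{tip}), or at least three edges meet, with consecutive angles in $(0,\pi)$.
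\item[(iii)] If $\Sigma$ has a tip, then $u\notin W^{2,\,5/2}(\Omega_1)$. There is always a tip if $\Omega_1$ is not simply connected. If there is no tip, then $u\in W^{2,\,p}(\Omega_1)$ for all $p<\infty$.
\end{enumerate}
\end{thm}

One cannot take $\mathcal G=\mathcal K$. The radial map from an annulus to a disk collapses the hole to a point, and its potential is not in $W^{2,\,2}$. This example shows that the range $p<2$ proved in \cite{MR} is optimal. By Theorem \ref{Main} it is unstable: for each domain in the class of \cite{MR} with smooth boundary and at least one hole, the generic threshold is exactly $5/2$.

Part of the interest in these questions comes from the semigeostrophic equations. There $\Omega_1$ is a patch of potential vorticity, $\Omega_2$ is the physical domain, and $\Sigma$ is a system of weather fronts (see \cite{MR}, \cite{McR}). The physical velocity is expressed through $D^2u$, so $p=2$ is the natural threshold for it to be square integrable.

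For two convex domains the boundary theory is well developed (\cite{C2}, \cite{CLW}, \cite{SY}, \cite{CT}). For non-convex sources, besides \cite{MR}, there are $C^{1,\,\alpha}$ estimates for domains with convex holes \cite{AC} and $W^{2,\,1+\eps}$ estimates for polygons \cite{HL}. As for the singular set, Yu \cite{Y} and Figalli \cite{F1} showed that in the plane the discontinuities lie on countably many $C^1$ curves, up to a countable set. The sharp dimension bound for smooth domains in $\R^n$ was recently proved in \cite{CLLLW}. Finer results are known for special geometries: two disjoint convex sets (Chen--Liu \cite{CL}) and polygons (Chen--Li--Liu \cite{CLL}, McCann--Rakshit \cite{McR}). In those cases the boundary has no curved concave part. Curved concave parts are the main difficulty here, since they allow new branches of $\Sigma$ to appear at arbitrarily small scales.

The proof has a local and a global part. Locally, we follow \cite{MR} in sorting boundary points by the shape of their sections. At \emph{subcritical} points the boundary looks flat in some section, and $u$ is almost $C^{1,\,1}$. At \emph{critical} points we show that $u$ is asymptotic to one model solution, with first correction $\beta\Re\zeta^4$ in a conformal coordinate $\zeta$. If $\beta>0$, the point is isolated and $|D^2u|$ behaves roughly like $(d+t^4)^{-1/2}$, where $t$ and $d$ are tangential and normal coordinates. This explains the exponent $5/2$. Globally, we add $\xi_1\cos2\theta+\xi_2\sin2\theta$ to the support function of $\Omega_2$. The difference of two solutions in this family has at most four nodal domains, whichever affine function is subtracted. Hence two solutions cannot degenerate at the same boundary point. Since there are two parameters and the boundary is one-dimensional, most solutions do not degenerate anywhere.

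Comparing members of a family is how generic regularity is proved in the obstacle problem (\cite{Mo}, \cite{FRS}). The families there are monotone. We replace monotonicity by a count of nodal domains, in the tradition of Rad\'o \cite{Ra} and Alessandrini \cite{Al}. Our classification of blow-ups uses a reflection suggested by the Schwarz function in Sakai's theorem \cite{Sa}. The holomorphic form of the equation is classical, and was recently applied to planar transport by Rakshit and Sen \cite{RS}.

Section \ref{Preliminaries} treats sections and subcritical points. Section \ref{KeyLemmas} contains the analysis of critical points and the comparison of two solutions. Theorem \ref{Main} is proved in Section \ref{ProofMain}, and open questions are listed in Section \ref{Future}. Three auxiliary results are proved in the appendix.

\section{Preliminaries}\label{Preliminaries}
Constants $c,\,C$ may depend on $\Omega_1$, and unless stated otherwise they are locally uniform in $\Omega_2$. We write $a\sim b$ if $c\le a/b\le C$. A \emph{solution} is a convex function on $\R^2$ with $\det D^2u=\chi_\Omega$, where $\Omega$ is $\Omega_1$ or $P=\{x_2>-x_1^2/2\}$. The model solution in $P$ is
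$$w_0=\tfrac13(2x_2+x_1^2)_+^{3/2}.$$
We denote the tangent plane to $u$ at $x$ by $\ell_x$.

We recall some standard facts (see \cite{C1}, \cite{F2}). Solutions are $C^1$, and they are strictly convex and analytic in $\Omega$; apply \cite[Lemma 6.1]{MR} to $u^*$ and to $u$. If $\det D^2u=1$ in a disk, then $|D^2u|$ at the center is bounded in terms of the radius and $\sup|u|$ (Heinz \cite{He}). Locally uniform convergence of solutions therefore implies $C^1$ convergence, and smooth convergence inside $\Omega$. Up to constants, the solution of \eqref{MA} depends continuously on $\Omega_2$. The \emph{contact set}
$$K(x)=\{u=\ell_x\}=\{\nabla u=\nabla u(x)\}$$
is closed and convex, contains no line, and is upper semicontinuous in $x$ and $u$. It is either a point of $\Omega$ or disjoint from $\Omega$. Each of its extreme points lies in sets $\{u<\ell\}$ of arbitrarily small diameter with $\ell$ affine, and hence lies in $\overline\Omega$.

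Let $W$ be the difference of two convex functions with Monge--Amp\`ere measure $\chi_\Omega$ in a convex set. By the comparison principle, $W-\ell$ satisfies the maximum and minimum principles for every affine $\ell$. In $\Omega$ it solves a linear elliptic equation with analytic coefficients. So unless $W$ is affine there, $\nabla W$ is open, discrete and orientation-reversing in $\Omega$. Moreover, if $\ell$ is tangent to $W$ at $x\in\Omega$, then $W-\ell$ has $2k$ nodal sectors at $x$, where $k\ge2$ is its order of vanishing, and
\begin{equation}\label{Sectors}
\text{the $k$ positive sectors lie in different components of }\{W>\ell\}.
\end{equation}
Indeed, otherwise a Jordan curve through $x$ in $\{W\ge\ell\}$ would enclose a negative sector.

If $T$ is convex and symmetric and $0\le u-\ell\le h$ on $x+T$, then $\nabla(u-\ell)$ maps $x+\frac12T$ into $2h$ times the polar of $T$. Hence
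\begin{equation}\label{Volume}
|\Omega\cap(x+\tfrac12T)|\,|T|\le Ch^2 .
\end{equation}
In particular, a convex subset of $\Omega$ on which $0\le u-\ell\le h$ has area at most $Ch$.

To study a boundary point we make a unimodular affine change of variables and subtract a tangent plane. Then the point is the origin, $u\ge u(0)=0$, and locally $\Omega=\{x_2>a(x_1)\}$ with $a(0)=a'(0)=0$. We set
$$d=x_2-a(x_1),\quad x(t)=(t,a(t)),\quad \gamma(t)=\nabla u(x(t)),\quad \psi(t)=u_2(x(t)),$$
and $Q_r=[-r,r]\times[-r^2/4,r^2]$. Let
$$\zeta=t+is=x_1+iu_2,\qquad \omega=u_1+ix_2 .$$
The map $x\mapsto\zeta$ takes $\Omega$ locally onto $\{s>\psi(t)\}$, and $\omega$ is a holomorphic function of $\zeta$. The partial Legendre transform $U=sx_2-u$ is harmonic in $\zeta$, and $f:=U_s=x_2$ satisfies
\begin{equation}\label{HessianFormula}
f_s>0,\qquad D^2u=\frac1{f_s}\begin{pmatrix}|\nabla f|^2&-f_t\\-f_t&1\end{pmatrix}.
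\end{equation}

We use the symmetric sections
$$T_h(x)=\{z:\ u(x+z)+u(x-z)-2u(x)<h\}.$$
They are bounded convex sets that depend continuously on $u$ and $x$, and $0\le u-\ell_x<h$ on $x+T_h(x)$. The centered section of height $h$ used in \cite{C2}, \cite{MR} lies between $x+C_0^{-1}T_h$ and $x+C_0T_h$, with $C_0$ absolute. Since $\det D^2u\le1$, Alexandrov's estimate gives
\begin{equation}\label{Area}
|T_h(x)|\ge ch .
\end{equation}
The following bound is proved in the appendix. For $\Omega_1$ we only consider small heights from now on.

\begin{prop}\label{Growth}
For $x\in\partial\Omega_1$ we have $B_{ch^{2/3}}\subset T_h(x)\subset B_{Ch^{1/3}}$. In particular, $x$ is an extreme point of $K(x)$.
\end{prop}

Let $0\in\partial\Omega$. Let $\Lambda_h$ and $\lambda_h$ be the suprema of $z_1$ and $z_2$ on $T_h=T_h(0)$, and let $\|\cdot\|_h$ be the norm with unit ball $T_h$. Let $\delta(h)$ be the least $\delta$ such that
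$$\partial\Omega\cap C_0T_h\subset\{|z_2|\le\delta\lambda_h\|z\|_h^2\}.$$
This number is affine invariant. If $|a(t)|\le\kappa t^2$ for $|t|\le C_0\Lambda_h$, then by \eqref{Area}
\begin{equation}\label{FlatTest}
\delta(h)\le\kappa\Lambda_h^2/\lambda_h\le C\kappa\Lambda_h^3/h .
\end{equation}

\begin{lem}\label{Flat}
There is an absolute constant $\delta_0>0$ such that, if $\delta(h_0)\le\delta_0$, then for all $\eps>0$ and $h\le h_0$,
$$c_\eps(h/h_0)^{1/2+\eps}\,T_{h_0}\subset T_h\subset C_\eps(h/h_0)^{1/2-\eps}\,T_{h_0}.$$
\end{lem}
\begin{proof}
We claim that for each $\eps>0$ and all small $\tau$ we have $T_{\tau h}\subset\tau^{1/2-\eps}T_h$, provided $\delta(h)$ is small depending on $\eps$ and $\tau$.

When $\delta(h)$ is small, \eqref{Volume} and \eqref{Area} give $|T_h|\sim h$. By compactness it thus suffices to treat a solution $v$ of $\det D^2v=\chi_{\{x_2>0\}}$ in a normalized section centered at $0$. By \cite[Proposition 2.3]{MR}, we have $v_{11}+|v_{12}|/v_{11}\le C$ in the upper half of a ball $B_c$. As in the proof of that result, $\zeta$ is holomorphic in $\omega$ on a half-disk of universal size. Its derivative $(1+iv_{12})/v_{11}$ has bounded imaginary part, so $1/v_{11}\le C|\log x_2|$. It follows that $|D^2v|\le C|\log x_2|$, and so $v-\ell_0\le\tau$ on the upper half-ball of radius $\tau^{1/2+\eps/2}$. If $z\in T_\tau$ and $z_2\ge0$, the same bound holds on the convex hull of $z$ and this half-ball. By \eqref{Volume} we get $|z|\le C\tau^{1/2-\eps/2}$, which proves the claim.

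By \eqref{Area} we also have $T_{\tau h}\supset c\tau^{1/2+\eps}T_h$. Hence $\delta(\tau h)\le C\tau^{1/2-3\eps}\delta(h)\le\delta(h)/2$, and the claim can be iterated. We choose $\delta_0$ to work for $\eps=1/10$. After a bounded number of steps we may switch to any smaller $\eps$.
\end{proof}

We call $T_h$ \emph{flat} if $\delta(h)\le\delta_0$. A boundary point is \emph{subcritical} if it has a flat section, and \emph{critical} otherwise. At a subcritical point $\Lambda_h^3/h\to0$, so by \eqref{FlatTest} subcriticality is an open condition on the pair $(u,x)$. Near such a point, for every $\eps>0$,
\begin{equation}\label{Round}
c_\eps|x'-x|^{2+\eps}\le(u-\ell_x)(x')\le C_\eps|x'-x|^{2-\eps}
\end{equation}
when $x\in\partial\Omega$ and $x'$ lies in $\overline\Omega$ or on the tangent line at $x$. The upper bound holds for all nearby $x'$, by Lemma \ref{Flat}. For the lower bound, let $r=|x'-x|$. The convex hull of $x'$ and $B_{r^{1+\eps}}(x)$ contains a convex subset of $\Omega$ of area $cr^{2+\eps}$. So $u-\ell_x\ge cr^{2+\eps}$ somewhere in this hull. By the upper bound with a smaller $\eps$, this happens at $x'$. In particular, $\gamma$ is injective near a subcritical point.

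\begin{lem}\label{Test}
Suppose that $|a(t)|\le\kappa t^2$. There is $\delta_1(\kappa)>0$ such that, if $u_2(0,\sigma)\le\delta_1\sqrt\sigma$, then $T_h(0)$ is flat for $h=\delta_1\sigma^{3/2}$.
\end{lem}
\begin{proof}
Let $z\in T_h$ with $z_2\ge0$ and $|z_1|\le c\sqrt\sigma$. We have $u\le h$ on the triangle with vertices $0,\,\sigma e_2,\,z$. Its dilation by $1/2$ about $\sigma e_2$ lies in $\Omega$, so $\sigma|z_1|\le Ch$. Since $T_h$ is convex and symmetric, $\Lambda_h\le C\delta_1\sqrt\sigma$. Now \eqref{FlatTest} gives $\delta(h)\le C\kappa\delta_1^2$.
\end{proof}

\begin{lem}\label{Hessian}
Let $x\in\Omega_1$ lie at small distance $d$ from $\partial\Omega_1$. If every boundary point within distance $C\sqrt d$ of $x$ has a flat section of height at least $h_0$, then $|D^2u(x)|\le C_\eps h_0^{-1/3}d^{-\eps}$ for all $\eps>0$.
\end{lem}
\begin{proof}
Choose $p\in\partial\Omega_1$ and $h$ with $x-p\in\frac12T_h(p)$, such that no boundary point has this property at height $h/2$. By Proposition \ref{Growth}, $cd^3\le h\le Cd^{3/2}$ and $|x-p|\le C\sqrt d$. Write $T=T_h(p)$. If a boundary point $q$ lay in $x+\frac1{32}T$, we would have $0\le u-\ell_p<h$ on $q+\frac14T$. Then $\frac1{16}T\subset T_{h/2}(q)$, contrary to the choice of $h$. Thus $x+\frac1{32}T\subset\Omega_1$.

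By \eqref{Area} and Heinz's estimate, $|D^2u(x)|\le Ch/\varrho^2$, where $\varrho$ is the inradius of $T$. Let $T_{h_1}(p)$ be flat, with $h_1\ge h_0$. If $h\ge h_1$ we use $\varrho\ge ch^{2/3}$. Otherwise we use $\varrho\ge c_\eps(h/h_1)^{1/2+\eps}h_1^{2/3}$.
\end{proof}

\begin{lem}\label{Cap}
If $x\in\partial\Omega$ and $K(x)=\{x\}$, then $\gamma$ is not injective near $x$. Let $J$ be a strictly concave arc of $\partial\Omega$, or an arc of the boundary of a bounded component of $\R^2\setminus\overline\Omega$. If the endpoints of $J$ lie in the same contact set, then $J$ contains a critical point.
\end{lem}
\begin{proof}
In the first case, points outside $\overline\Omega$ near $x$ have contact sets near $x$, and these have at least two extreme points. In the second case, suppose that $\gamma$ is locally injective on $J$. Then there is a shortest subarc $J'$ whose endpoints lie in one contact set $K$. The interior of $J'$ misses $K$, so $J'$ and its chord bound a Jordan domain outside $\overline\Omega$. A point of this domain near the middle of $J'$ has a contact set that cannot meet the chord. That contact set has two extreme points in the interior of $J'$, which contradicts minimality.
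\end{proof}

\section{Key Lemmas}\label{KeyLemmas}
Let $0\in\partial\Omega_1$ be critical. By Proposition \ref{Growth} and \eqref{FlatTest}, we have $a''(0)\ne0$ and $\lambda_h\le C\Lambda_h^2\le Ch^{2/3}$. Combining this with \eqref{Area} and Lemma \ref{Test} gives, for small $r$ and $\sigma$,
\begin{equation}\label{Critical}
u\le Cr^3,\quad|u_1|\le Cr^2,\quad|u_2|\le Cr\quad\text{in }Q_r,\qquad u_2(0,\sigma)\ge\delta_1\sqrt\sigma .
\end{equation}
A \emph{blow-up} is a limit of $r^{-3}u(rx_1,r^2x_2)$ along a sequence $r\to0$. Blow-ups satisfy \eqref{Critical} at all scales, and a blow-up of a blow-up is a blow-up. Our first lemma identifies one of them.

\begin{lem}\label{BlowUp}
At a critical point we have $a''(0)<0$. If we normalize so that $a''(0)=-1$, then $w_0$ is a blow-up.
\end{lem}
\begin{proof}
Suppose that $a''(0)>0$. Then $\gamma$ is injective near $0$. By Lemma \ref{Cap}, for small $t$ the set $K(x(t))$ contains a point $x^*(t)$ at a fixed distance $c$ from $x(t)$. As $t\to0$ these points accumulate in $K(0)\subset\{x_2\le0\}$. Since $0$ is extreme in $K(0)$, we may assume that $-ce_1\notin K(0)$.

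Let $t<0$ be small. If $x_2^*\le-c'$, then the monotonicity inequality $\gamma(t)\cdot x^*\ge0$ and \eqref{Critical} give $\psi(t)\le Ct^2$. Otherwise $x^*$ is near $ce_1$. Then the segment from $x(t)$ to $x^*$ meets $\{x_1=0,\,x_2\le0\}$, and so $\psi(t)\le0$. For $t>0$ we have $\psi(t)\le Ct$. Hence the domain of $f$ contains, near $0$, a sector around the $s$-axis of opening greater than $\pi/2$. As $f$ is positive and harmonic there, $f(0,s)\ge cs^\alpha$ for some $\alpha<2$. But $f(0,s)\le Cs^2$ by \eqref{Critical}, a contradiction.

Now let $a''(0)=-1$. A first blow-up is a solution in $P$, and by Lemma \ref{Parabola} in the appendix it has $\psi\le Ct^2$ near $0$. A second blow-up then has $\psi\le0$, so its function $f_s$ is positive and harmonic in $\{s>0\}$. By the Herglotz formula,
$$\frac{f_s(0,s)}s=c_0+\int\frac{d\nu(t)}{t^2+s^2},\qquad c_0\ge0,\quad\nu\ge0 .$$
Since $f(0,s)\le Cs^2$, this has a finite limit $c_1>0$ as $s\to0$. For a third blow-up the left side is constant, so $\nu=0$ and $f_s=c_1s$. As $f_s>0$ in $\{s>\psi\}$, we get $\psi=0$. Thus $f=(c_1s^2-t^2)/2$, and $c_1=1$ because $f$ is harmonic. This blow-up equals $w_0$ in $P$, and it vanishes outside $P$ by convexity.
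\end{proof}

Next we linearize around the model. To do so we need an exact solution close to $w_0$ in the given domain. Let $A$ be harmonic in the upper half-plane and smooth up to the real axis, with $A(t,0)=a(t)$ near $0$. After adding a combination of the functions $\Im\zeta^k$, $k\le7$, we may assume that
$$A_s(t,0)=t^6+O(t^7).$$
Since $A_{ss}=1+O(|\zeta|)$, we have $A_s>0$ in a small open half-disk. Let $B+iA$ be holomorphic with $B(0)=0$. Define $w$ near $0$ by $w(0)=0$ and
$$\nabla w(t,A(t,s))=(B(t,s),s)\quad\text{for }s\ge0,\qquad\nabla w=(B(x_1,0),0)\quad\text{outside }\Omega_1 .$$
Then $w$ is $C^1$ and convex, $\det D^2w=\chi_{\Omega_1}$, and $w=O(x_1^8)$ outside $\Omega_1$. The construction can be made to depend continuously on the base point. We put
$$W=u-w,\qquad\hat\zeta(x)=x_1+iw_2(x),\qquad E(r)=r^{-3}\sup_{Q_r}|W|+r^4 .$$

In the next two lemmas we fix $r$, write $E=E(r)$, and rescale so that $Q_r$ becomes $Q_1$. Thus $|W|\le E$ in $Q_1$. As $E\to0$ we have $a''\to-1$ and $A_{ss}\to1$, while $A_s(t,0)=o(E)$ and $|w|+|\nabla w|=o(E)$ outside $\Omega$.

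\begin{lem}\label{Linear}
There is $\rho>0$ such that the following holds if $E$ is small. We have
\begin{equation}\label{Gradient}
|\nabla W|\le CE\quad\text{in }\overline\Omega\cap Q_{1/2}.
\end{equation}
Moreover, there is a harmonic function $H$ in $B_{3\rho}$, even in $s$, with $|H|\le CE$ and
\begin{align}
|f-A+H_s|&\le CE^2\quad\text{in }B_{2\rho}\cap\{s\ge CE\},\label{LinF}\\
|W-H(\hat\zeta)|&\le CE^2\quad\text{in }\overline\Omega\cap\{|\hat\zeta|\le2\rho\}.\label{LinW}
\end{align}
\end{lem}
\begin{proof}
At a fixed distance from $\partial\Omega$ and $\partial Q_1$ we have $|\nabla W|\le CE$. In $\Omega$ this is an interior estimate for the linear equation satisfied by $W$. Outside $\Omega$ it follows from convexity and $0\le u\le CE$.

Now let $x\in\Omega\cap Q_{1/2}$, let $\ell$ be tangent to $W$ at $x$, and suppose that $|\nabla\ell|>ME$. The boundary is close to a parabola, which contains no segment. So the line through $x$ orthogonal to $\nabla\ell$ contains a segment around $x$ with endpoints in $Q_{3/4}$ at distance at least $2c$ from $\partial\Omega$. Consider the rectangle of half-width $c$ around this segment. If $M$ is large, then $W-\ell$ has opposite signs on the two sides parallel to the segment, and is strictly monotone on the other two. It is therefore positive on exactly one boundary arc. By the maximum principle, $\{W>\ell\}$ is connected in the closed rectangle. This contradicts \eqref{Sectors}, unless $W$ is affine in $\Omega\cap Q_1$, in which case \eqref{Gradient} is clear.

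Write $s=u_2(x)$ and $\sigma=w_2(x)$. Then $|s-\sigma|\le CE$ and $f(t,s)=A(t,\sigma)$. Hence $|\psi|\le CE$, and
\begin{equation}\label{fA}
|f-A|\le CEs\quad\text{for }s\ge s_0:=CE .
\end{equation}
So the harmonic function $f-A$ is $O(E)$, and it is $O(E^2)$ on $\{s=s_0\}$. By the maximum principle it is within $CE^2$ of a harmonic function of size $CE$ that is odd about this line. Translating that function by $s_0$ changes it by $O(E^2)$. This gives an odd harmonic function $-H_s$ satisfying \eqref{LinF}. It determines the even harmonic function $H$ up to an affine function of $t$.

Let $\tilde H=U_w-U$ be the difference of the partial Legendre transforms. It is harmonic for $s>s_0$, and there
$$W(x)=\tilde H(t,s)-\big[U_w(t,s)-U_w(t,\sigma)-(s-\sigma)A(t,\sigma)\big]=\tilde H(t,s)+O(E^2).$$
Since $(\tilde H-H)_s=O(E^2)$, we may choose the affine function so that $\tilde H-H=O(E^2)$ in a smaller disk. Then $|H|\le CE$, and \eqref{LinW} follows where $s\ge s_0$. The remaining points lie in $\{d\le CE^2\}$, where we use \eqref{Gradient}.
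\end{proof}

The next lemma shows that a positive quadratic term forces subcritical behavior.

\begin{lem}\label{Exit}
For each $\eta>0$ there are $E_0,\,\tau>0$ with the following property. If $E\le E_0$, $|t_1|\le\rho$ and
$$\psi(t_1)+H_{tt}(t_1,0)\ge\eta E,$$
then the section of height $\tau E^3$ at $x(t_1)$ is flat.
\end{lem}
\begin{proof}
Consider a sequence satisfying the hypothesis, with $E\to0$. Move $x(t_1)$ to the origin, shear vertically so that the boundary is tangent to $e_1$, subtract the tangent plane, and rescale $Q_E$ to $Q_1$. By \eqref{Gradient} and \eqref{LinF}, on sets that exhaust the plane we have
\begin{equation}\label{ExitLimit}
|\psi|\le C,\qquad d=\tfrac12s^2+\mu s+O(1)\quad\text{for }s\ge C,
\end{equation}
up to errors that tend to zero locally. Here $\mu\in[\eta,C]$.

The function $u_2$ is locally bounded in $\overline\Omega$. By \eqref{HessianFormula}, $u_{11}$ is locally bounded on a high horizontal line. So on compact subsets of $\overline\Omega$, the function $u$ is an affine function of $x_1$ plus a bounded term. Since $u\ge u(0)=0$, it is bounded there, and by convexity it is locally bounded in the plane. A subsequence thus converges to a solution in $P$ satisfying \eqref{ExitLimit}. We now work with this limit.

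Let $s^*=\sup\psi\ge0$. In $\{s>s^*\}$ the function
$$d-\tfrac12(s-s^*)^2-(\mu+s^*)(s-s^*)$$
is harmonic and bounded, with nonnegative boundary values. Hence $d\ge\mu(s-s^*)$, that is,
\begin{equation}\label{LinearGrowth}
u_2\le s^*+d/\mu\quad\text{in }P .
\end{equation}
At a critical point $x(t)$, Lemma \ref{Test} gives $u_2(x(t)+\sigma e_2)\ge\psi(t)+\delta_1\sqrt\sigma$ for all $\sigma>0$. With \eqref{LinearGrowth} this yields $\psi(t)\le s^*-\mu\delta_1^2/4$.

An unbounded contact set contains a downward vertical ray, and so $u_2$ attains its minimum on it. Thus if $\psi(t)>\inf\psi$, then $K(x(t))$ is bounded. By Lemma \ref{Cap} there is a critical point in this set or above one of its chords, and there $\psi\ge\psi(t)$. So $\psi(t)\le s^*-\mu\delta_1^2/4$ whenever $\psi(t)>\inf\psi$. It follows that $\psi$ is constant and $s^*=0$.

Now \eqref{LinearGrowth} gives $u_2(0,\sigma)<\delta_1\sqrt\sigma$ for $\sigma=(\eta\delta_1/2)^2$. The same inequality holds far along the sequence, and Lemma \ref{Test} completes the proof.
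\end{proof}

We return to the unscaled variables.

\begin{lem}\label{Expansion}
At a critical point there is $\beta\ge0$ such that
\begin{align}
W&=\beta\Re\hat\zeta^4+O(|\hat\zeta|^{24/5})\quad\text{in }\overline{\Omega_1},\label{ExpW}\\
f&=A+4\beta\Im\zeta^3+O(|\zeta|^{19/5})\quad\text{in each sector }\{s\ge\eps|t|\}.\label{ExpF}
\end{align}
These estimates are uniform for critical pairs $(u,x)$ near a given one. In particular, $\beta$ is continuous on the set of critical pairs.
\end{lem}
\begin{proof}
Suppose that $E(r)$ is small, and rescale. By \eqref{LinW} we have $H(t,0)\ge-o(E)$ and $H(0)=o(E)$. By Lemma \ref{Exit} with $t_1=0$, we have $H_{tt}(0)\le o(E)$. Any limit of $H/E$ as $E\to0$ is therefore nonnegative on the axis and vanishes to third order at $0$, so it is $O(|\zeta|^4)$. Thus, for fixed small $\theta$ and $E$ small enough, $|W|\le C\theta^4E$ in $\overline\Omega\cap Q_\theta$. The same bound holds in the rest of $Q_\theta$ by convexity. Hence
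$$E(\theta r)\le\theta^{9/10}E(r).$$
By Lemma \ref{BlowUp}, $E(r_0)$ is small for some $r_0$, and this persists for nearby pairs. Iterating gives $E(r)\le Cr^{9/10}$.

Let $H_r$ be the function of Lemma \ref{Linear} at scale $r$, written in the unscaled variables. Then $W-H_r(\hat\zeta)=O(r^{24/5})$ for $|\hat\zeta|\le2\rho r$, so $H_r-H_{r/2}=O(r^{24/5})$ in $B_{\rho r}$. Summing over dyadic scales, we find an even harmonic polynomial of degree at most four that is within $Cr^{24/5}$ of $H_r$ in $B_{cr}$. Since $W=O(r^{39/10})$ in $Q_r$, this polynomial is $\beta\Re\zeta^4$. We have $\beta\ge0$ because $u\ge0$. Finally, \eqref{ExpF} follows from \eqref{LinF}.
\end{proof}

Note that $u(x(t))=\beta t^4+O(|t|^{24/5})$. So the condition $\beta>0$ does not depend on our choices.

\begin{lem}\label{Tip}
Suppose that $\beta>0$. Then for small $t\ne0$ the point $x(t)$ has a flat section of height $\sim t^6$. This is uniform for nearby critical pairs. Moreover, near $0$,
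\begin{equation}\label{TipHessian}
|D^2u|\sim d^{-1/2}\ \text{ if }d\ge Cx_1^4,\qquad|D^2u|\le C_\eps x_1^{-2}d^{-\eps}\ \text{ if }d\le Cx_1^4 ,
\end{equation}
with constants that depend on $\beta$.
\end{lem}
\begin{proof}
We rescale by $r=|t|/\rho$, so that the point becomes $x(t_1)$ with $t_1=\pm\rho$. As $r\to0$ we have $E(r)\sim r$ and $H/r\to\beta\Re\zeta^4$. By \eqref{Gradient}, $\gamma(t_1)/r$ is bounded; let $(y_1,y_2)$ be a limit point. Since $u$ lies above its tangent plane at $x(t_1)$, the function
$$\tau\mapsto\beta\tau^4-y_1\tau+y_2\tau^2/2$$
on $[-2\rho,2\rho]$ attains its minimum at $t_1$. Its excess over this minimum is
$$(\tau-t_1)^2\big[\beta(\tau+t_1)^2+2\beta t_1^2+y_2/2\big].$$
Taking $\tau=-t_1$ gives $y_2\ge-4\beta\rho^2$. Therefore
$$\psi(t_1)+H_{tt}(t_1,0)\ge(8\beta\rho^2-o(1))\,r,$$
and Lemma \ref{Exit} gives a flat section of unscaled height $\tau E(r)^3r^3\sim t^6$.

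The second estimate in \eqref{TipHessian} now follows from Lemma \ref{Hessian}. For the first, \eqref{fA} and $E(r)\le Cr$ give $|\nabla(f-A)|\le C|\zeta|^2$ where $s\ge C|\zeta|^2$. After enlarging $C$, we have $f_s\sim s\sim\sqrt d$ and $|\nabla f|\le C$ in this region. We conclude by \eqref{HessianFormula}.
\end{proof}

We turn to the global part. Fix a domain in $\mathcal K$ with support function $h_0$. For small $\xi\in\R^2$, let $\Omega_2^\xi\in\mathcal K$ have support function
$$h_\xi=h_0+\xi_1\cos2\theta+\xi_2\sin2\theta+c(\xi),$$
where the constant $c(\xi)$ makes the area equal to one. Let $u_\xi$ be the corresponding solution of \eqref{MA}.

\begin{lem}\label{Nodal}
Let $W=u_\xi-u_{\tilde\xi}$ with $\xi\ne\tilde\xi$. For every affine $\ell$, the set $\{W>\ell\}$ has at most two components. Moreover, $\nabla W$ is injective and $D^2W\ne0$ in $\Omega_1$.
\end{lem}
\begin{proof}
As $R\to\infty$, the gradient $\nabla u_\xi(Re^{i\theta})$ converges uniformly to the point of $\partial\Omega_2^\xi$ with outer normal $e^{i\theta}$. Hence $R^{-1}(W-\ell)(Re^{i\theta})$ converges in $C^1$ to a trigonometric polynomial $q$ of degree two. This polynomial takes both signs, because neither of two distinct convex domains of equal area can contain the other. Counting zeros, $\{q>0\}$ consists of at most two arcs, and $q$ has at most one multiple zero.

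Each of these arcs determines a component of $\{W>\ell\}$ on which $W-\ell$ is unbounded. Suppose that $V$ is another component. It is unbounded by the maximum principle. Near a simple zero of $q$ the function $W-\ell$ is monotone in $\theta$ for large $R$, so $V$ can only go to infinity in the direction $e$ of the multiple zero. Also, $W-\ell=o(|x|)$ in $V$. Then, for $C$ large and $\eps$ small, $W-\ell-\eps(e\cdot x+C)$ has a positive maximum in $V$ and is negative on $\partial V$. This is impossible, which proves the first assertion.

The function $W$ is not affine in $\Omega_1$, since the two targets are not translates. So \eqref{Sectors} gives $D^2W\ne0$. Suppose that the tangent planes to $W$ at two points $x,\,x'\in\Omega_1$ are $\ell$ and $\ell+m$, with $m\ge0$. Let $V_1,\,V_2$ be the components of $\{W>\ell\}$. If $m=0$, a Jordan curve in $V_1\cup V_2\cup\{x,x'\}$ encloses a negative sector at $x$, which is impossible. If $m>0$, say $x'\in V_1$. Then $V_1$ contains two components of $\{W>\ell+m\}$ by \eqref{Sectors}, and $V_2$ contains a third. This is also impossible.
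\end{proof}

\begin{lem}\label{TwoPoints}
Let $0$ be critical for $u_{\xi_0}$, and let $x^*=(0,\sigma)$ with $\sigma>0$ small and fixed. Let $x(t)$ and $x(\tilde t)$ be critical for $u=u_\xi$ and $\tilde u=u_{\tilde\xi}$, with coefficients $\beta$ and $\tilde\beta$. Assume that $\xi,\,\tilde\xi$ are close to $\xi_0$ and that $t,\,\tilde t$ are small.
\begin{enumerate}
\item[(a)] If $\beta=\tilde\beta=0$, then $|D^2u(x^*)-D^2\tilde u(x^*)|\le C|t-\tilde t|^{3/4}$.
\item[(b)] If $t=\tilde t$ and neither of the two contact sets at $x(t)$ is a point, then $\xi=\tilde\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Assume that $\xi\ne\tilde\xi$, and subtract from each solution its tangent plane at its critical point. We use the same vertical direction at all boundary points near $0$. The adapted coordinates then differ by translations, vertical shears and diagonal scalings, which act on $\zeta$ by translations and dilations.

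The function $g=\omega-\tilde\omega$ is holomorphic in $\zeta$. If $g(\zeta)=p$ is real, then $\nabla(u-\tilde u)=(p,0)$ at the point of $\Omega_1$ corresponding to $\zeta$. By Lemma \ref{Nodal}, $g$ takes each real value at most once.

For (a), let $r\ge|t-\tilde t|$ be positive and small. The difference $A-\tilde A$ is bounded and harmonic, and it vanishes on the axis. Its normal derivative is $O(r^6)$ on $[t-r,t+r]$, so it is $O(r^7)$ in $B_{Cr}(t)$. By \eqref{ExpF}, we have $\Im g=O(r^{19/5})$ where $|\zeta-t|\sim r$ and $s\sim r$. After subtracting a real constant, the same bound holds for $g$. We apply Lemma \ref{LengthArea} from the appendix, with $\alpha=3+1/20$ and a fixed outer radius. It gives $|g|\le Cr^{3/4}$ in a fixed disk around the point corresponding to $x^*$. Part (a) now follows from the Cauchy estimates and \eqref{HessianFormula}.

For (b), take $t=\tilde t=0$. If $\beta=\tilde\beta$, the same argument applies with $r\to0$. It gives $D^2u(x^*)=D^2\tilde u(x^*)$, contrary to Lemma \ref{Nodal}. So suppose that $\beta>\tilde\beta$, and let $W=u-\tilde u$. By \eqref{ExpW}, near $0$ the function $W$ is positive on the arcs $\arg\hat\zeta=0,\,\pi/2,\,\pi$, and negative on the arcs $\arg\hat\zeta=\pi/4,\,3\pi/4$. By Lemma \ref{Nodal}, two of the positive arcs extend to a Jordan curve $J\subset\{W>0\}\cup\{0\}$.

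By the minimum principle, $J$ encloses neither negative arc. Hence $J$ coincides with $\partial\Omega_1$ near $0$, and encloses the side opposite to $\Omega_1$. The contact set of $u$ contains a segment $[0,z]$ with $z_2<0$. On it $W\le0$, so $z$ lies inside $J$. As $\eps\to0^+$, we have $W+\eps x_2\ge-o(\eps)$ on $J$, while $W+\eps x_2\le\eps z_2$ at $z$. This contradicts the minimum principle.
\end{proof}

\section{Proof of Theorem \ref{Main}}\label{ProofMain}
\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Call a critical point $x$ \emph{simple} if $\beta>0$ and $K(x)=\{x\}$. Let $\mathcal G$ be the set of $\Omega_2\in\mathcal K$ for which all critical points are simple.

\medskip
\emph{Step 1: $\mathcal G$ is open and dense.} The set of critical pairs $(\Omega_2,x)$ is closed. Critical pairs near a simple one have $\beta\ge c$, and their contact sets are small by upper semicontinuity. By \eqref{ExpW} these contact sets have no second extreme point, so the pairs are simple. Since $\partial\Omega_1$ is compact, $\mathcal G$ is open.

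For density, consider the family $u_\xi$, with $\xi$ in a small closed disk. The critical pairs with $\beta=0$ form a compact set. We cover it by finitely many closed neighborhoods to which Lemma \ref{TwoPoints} applies, and let $D$ be the compact set of parameters arising from one of them. By Lemma \ref{Nodal}, the map $\xi\mapsto D^2u_\xi(x^*)$ is a continuous injection into the surface $\{\det=1\}$. It is therefore open, by invariance of domain. By Lemma \ref{TwoPoints}(a), the image of $D$ has Hausdorff dimension at most $4/3$. Thus $D$ is nowhere dense, and there are arbitrarily small $\xi_0$ for which every critical point has $\beta>0$.

By Lemma \ref{Tip}, there are finitely many disjoint short arcs such that, for $\xi$ near $\xi_0$, all critical points of $u_\xi$ lie in these arcs. Each arc contains at most one of them, and it has $\beta>0$. The parameters for which a given arc contains a non-simple critical point form a closed set. On this set the position of the point is continuous, and it is injective by Lemma \ref{TwoPoints}(b). A disk admits no continuous injection into a line, so the set is nowhere dense. Hence $\Omega_2^\xi\in\mathcal G$ for arbitrarily small $\xi$.

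\medskip
From now on let $\Omega_2\in\mathcal G$. By Lemma \ref{Tip} there are finitely many critical points.

\medskip
\emph{Step 2: Integrability.} Near a subcritical point, Lemma \ref{Hessian} gives $|D^2u|\le C_\eps d^{-\eps}$, so $D^2u\in L^p$ for all $p$. Near a critical point, let $p>2$. By \eqref{TipHessian}, the integral of $|D^2u|^p$ along the line $x_1=t$ is at least $c|t|^{4-2p}$ and at most $C_\eps|t|^{4-2p-\eps}$. Thus $D^2u\in L^p$ there exactly when $p<5/2$.

If $\Omega_1$ has a hole, the contact set of a point in the hole has two extreme points on its boundary. Lemma \ref{Cap} then gives a critical point. We will see that critical points correspond to tips, and this will prove (iii).

\medskip
\emph{Step 3: The structure of $\Sigma$.} For $y\in\Gamma:=\nabla u(\partial\Omega_1)$, let $K_y$ be the contact set with gradient $y$. It is unbounded exactly when $y\in\partial\Omega_2$. By Proposition \ref{Growth}, its extreme points are the points of $K_y\cap\partial\Omega_1$. By Lemma \ref{Cap}, $K_y$ is a single point exactly when it contains a critical point. Call $y$ \emph{regular} if $K_y$ is a segment or a ray. Fix $y_0\in\Gamma$, and let $y\in\Gamma\setminus\{y_0\}$ be close to $y_0$. We claim that $y$ is regular.

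Suppose first that $K_{y_0}$ is a critical point. By Lemma \ref{Cap}, $\gamma$ is injective on each side of it. So $K_y$ is a short segment joining the two sides, and $\Sigma$ is locally a single arc ending at $y_0$. Thus $y_0$ is a tip.

Otherwise the extreme points of $K_{y_0}$ are subcritical, and $\gamma$ is injective near each of them. So there are finitely many, say $p^1,\dots,p^m$, and $K_y$ has at most one extreme point near each. By monotonicity,
\begin{equation}\label{Monotone}
(y-y_0)\cdot(x-x')\ge0\quad\text{for }x\in K_y,\ x'\in K_{y_0}.
\end{equation}
Hence, if $y\to y_0$ from a direction $e$, then all limit points of $K_y$ lie in the face of $K_{y_0}$ with outer normal $e$. This face is a point, a segment or a ray. It follows that $K_y$ has at most two extreme points, and only one if it is unbounded. This proves the claim.

So $\Gamma$ has finitely many irregular points, and their preimages form a finite set $F\subset\partial\Omega_1$. If $K_{y_0}$ is a ray, the argument shows that nearby $K_y$ are rays. If it is a segment, then nearby $K_y$ are segments whose endpoints $x^\pm(y)$ are continuous. In that case $\Sigma$ is locally the injective image of a boundary arc, and by \eqref{Monotone} it is a $C^1$ curve with normal $x^+-x^-$.

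Each of the finitely many components of $\partial\Omega_1\setminus F$ is therefore mapped into $\partial\Omega_2$ or onto an edge of $\Sigma$. At an end of an edge, the segments $K_y$ converge to a side of $K_{y_0}$, or else they shrink to a critical point and their direction tends to the tangent there. So the edges are $C^1$ up to their endpoints. There are no cycles, since $\Omega_2\setminus\Sigma=\nabla u(\Omega_1)$ is connected.

Finally, let $y_0\in\Omega_2$ be irregular and not a tip. Then $K_{y_0}$ is a polygon with $m\ge3$ vertices. The $2m$ boundary arcs issuing from the vertices are paired by the segments $K_y$, so $m$ edges meet at $y_0$. Each side of the polygon is a limit of such segments, as we see from points just outside its midpoint. Hence the edges leave $y_0$ along the outer normals to the $m$ sides, and consecutive angles lie in $(0,\pi)$.

\medskip
\emph{Step 4: Smoothness at regular points.} Let $y_0$ be regular, let $0$ be an extreme point of $K_{y_0}$, and normalize so that $y_0=0$. Let $\mathcal C$ be the piece of $\Sigma$ or $\partial\Omega_2$ onto which $\gamma$ maps a boundary arc around $0$. By \eqref{Round}, $K_0$ is transversal to $\partial\Omega_1$. So we may choose coordinates in which both $\partial\Omega_1$ and $\mathcal C$ are tangent to $e_1$. Again by \eqref{Round},
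\begin{equation}\label{BiHolder}
c_\eps|t-t'|^{1+\eps}\le|\gamma(t)-\gamma(t')|\le C_\eps|t-t'|^{1-\eps}.
\end{equation}
On an edge the endpoints $x^\pm(y)$ are thus $C^\alpha$ for every $\alpha<1$. In either case $\mathcal C$ is $C^{1,\,\alpha}$.

The map $z=\zeta+\omega=x+\nabla u(x)$ is a homeomorphism, and $\zeta,\,\omega$ are Lipschitz functions of $z$ that are holomorphic in $z(\Omega_1)$. Let $z(\tau)$ map the upper half-disk conformally onto the image of a half-neighborhood of $0$, with $z(0)=0$ and with the diameter going to $z(\partial\Omega_1)$. Then $\tau\mapsto(\zeta,\omega)$ is holomorphic, has finite energy, and is continuous up to the diameter. It maps the diameter into the surface $\partial\Omega_1\times\mathcal C$, whose tangent plane at $0$ is $\R^2\subset\mathbb C^2$. If such a totally real surface is $C^{k,\,\alpha}$, with $k\ge1$ and $0<\alpha<1$, then such a map is $C^{k,\,\alpha}$ up to the diameter (\cite{Ch}, see also \cite{IS}). So our map is $C^{1,\,\alpha}$.

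By monotonicity, the curve $x(t)+\gamma(t)$ is tangent to the real axis at $0$. Hence $z$ locally omits a sector of opening close to $\pi$. The Hopf lemma, applied to a power of $z$, gives $|z(i\tau)|\ge c_\eps\tau^{1+\eps}$. Therefore $z'(0)\ne0$. By \eqref{BiHolder}, if one of $\zeta'(0),\,\omega'(0)$ vanished then both would. So they are nonzero real numbers of the same sign.

The maps $\tau\mapsto x$ and $\tau\mapsto\nabla u(x)$ both have Jacobian $\Re(\omega'\overline{\zeta'})$, which is positive at $0$. Thus, whenever $\mathcal C$ is $C^{k,\,\alpha}$, the map $\nabla u$ is a $C^{k,\,\alpha}$ diffeomorphism up to the boundary near $0$. On an edge this makes the normal $x^+-x^-$ of class $C^{k,\,\alpha}$, so $\mathcal C$ is $C^{k+1,\,\alpha}$. By induction the edges are smooth, $u$ is smooth up to $\partial\Omega_1\setminus F$, and $\nabla u^*$ is smooth up to each side of each edge.
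\end{proof}

\section{Future Directions}\label{Future}
We close with some questions that Theorem \ref{Main} leaves open.
\begin{enumerate}
\item Show that generically every junction of $\Sigma$ is a triple junction. This would require a lower bound for the difference of two solutions that share a polygonal contact set.
\item Treat smooth non-constant densities, and non-convex $\Omega_2$. The convexity of $\Omega_2$ is essential in Lemma \ref{Nodal}.
\item Find the generic Sobolev exponent in higher dimensions, where the count of nodal domains is not available.
\item Describe how $\Sigma$ changes in a generic one-parameter family. This is the situation of an evolving semigeostrophic patch, and one expects new fronts to be born at critical points with $\beta>0$ and a nontrivial contact set.
\end{enumerate}

\section{Appendix}\label{Appendix}
We begin with the growth estimate. It rests on a gradient bound of Bernstein type, with the cutoff from Pogorelov's estimate.

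\begin{proof}[Proof of Proposition \ref{Growth}]
Suppose first that $x_0\in\partial\Omega_1$ is an extreme point of $K(x_0)$. Choose a small set $S=\{u<\ell\}$ containing $x_0$, and a unit vector $e$ close to the inner normal. Then $\chi_{\Omega_1}$ is nondecreasing in the direction $e$ near $S$. Mollifying and adding a small constant, we approximate $u$ in $S$ by smooth solutions $v$ of $\det D^2v=\varphi$ with $v=\ell$ on $\partial S$, where $\varphi>0$ and $\varphi_e\ge0$.

Fix a small $\theta>0$ and let $\eta=\ell-\theta-v$. In $\{\eta>0\}$ the gradient of $v$ is uniformly bounded. Let $k=v-\ell'$, where $\ell'$ is a tangent plane to $v$ at a point of this set, lowered slightly. Put
$$p=k_e,\qquad\Phi(p)=p^3+p^4,\qquad M=\max_{\{\eta>0\}}\frac{\Phi(p_+)\,\eta}{k}.$$
If $M>0$, then $G=\Phi(p)\eta-Mk$ has a local maximum at a point where $p,\,\eta>0$. For $L=v^{ij}\partial_{ij}$ we have $Lp\ge0$, $Lk=2$, $L\eta=-2$, and $v^{ij}p_i\partial_j=\partial_e$. So at this point
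$$0=G_e=\Phi'\eta v_{ee}+\Phi\eta_e-Mp,\qquad0\ge LG\ge\Phi''\eta v_{ee}+2\Phi'\eta_e-2\Phi-2M .$$
Eliminating $v_{ee}$ gives
$$M\,\frac{4p}{3+4p}=M\Big(\frac{p\Phi''}{\Phi'}-2\Big)\le\Big(\frac{\Phi\Phi''}{\Phi'}-2\Phi'\Big)\eta_e+2\Phi\le Cp^2 .$$
Hence $M\le C$. In the limit we obtain
$$(u_e(x')-u_e(x))_+^3\le C(u-\ell_x)(x')$$
for $x,\,x'$ near $x_0$. Taking $x'=x+\sigma e$ gives $u_e(x+\sigma e)-u_e(x)\le C\sqrt\sigma$. Using two independent directions $e$ and the convexity of $T_h$, we conclude that $T_h(x)\supset B_{ch^{2/3}}$ for $x$ near $x_0$. The constants persist for nearby solutions.

Any $x\in\partial\Omega_1$ is a convex combination of extreme points of $K(x)$, plus a recession vector. By convexity, $(u-\ell_x)(x+z)\le C_x|z|^{3/2}$ for small $z$. So $T_h(x)$ contains $B_b$, with $b=c_xh^{2/3}$. Suppose that it also contains a vector $z$ with $|z|\ge\sqrt b$. Then $|T_h|\ge b|z|$, and the interior ball condition gives $|\Omega_1\cap(x+\frac12T_h)|\ge cb^{3/2}$. By \eqref{Volume} we get $|z|\le C_xh^{1/3}$. In particular, $x$ is not the midpoint of a segment in $K(x)$. Thus every boundary point is extreme, and the constants are uniform by compactness.
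\end{proof}

The next lemma was used to classify blow-ups. Its proof needs two facts from plane topology. Let $\Psi$ be a continuous map of a planar domain with totally disconnected fibers. Suppose that $\deg(\Psi,D,p)<0$ whenever $D$ is a relatively compact subdomain and $p\in\Psi(D)\setminus\Psi(\partial D)$. Then $\Psi$ is open and discrete \cite{TY}. Consequently, near each point it has the form $\bar z^m$, up to orientation-preserving homeomorphisms of source and target \cite{St}. In particular, the points with $m>1$ are isolated.

\begin{lem}\label{Parabola}
Let $u$ be a solution in $P$ with $0\le u\le Cr^3$ in $Q_r$ for all $r$. Then $\psi(t)\le C't^2$ for small $t$.
\end{lem}
\begin{proof}
We may assume that $u\ne w_0$. Then $\gamma$ is not constant on any interval. Indeed, if $\gamma=q$ on an interval, then the holomorphic function $\omega-q_1+\frac i2(\zeta-iq_2)^2$ vanishes on a boundary segment of its domain. It then vanishes identically, which gives $u=w_0$.

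We can therefore choose $t_*>0$ with $\gamma(\pm t_*)\ne0$. Let $R=[-2t_*,2t_*]\times[-t_*^2/2,1]$. For $y$ in a small disk $N$ around $0$, let $x$ maximize $x\cdot y-u(x)$ over $R$, and set
$$\Psi(y)=2\nabla u(x)-y-\nabla w_0(x).$$
If there are several maximizers, they lie in one contact set outside $P$. So $\Psi$ is well defined and continuous. The maximizers lie near $K(0)\cap R$, so they can meet $\partial R$ only in the part of the bottom side outside $\overline P$. There are three cases.

If $x\in P$, then $y=\nabla u(x)$, and locally $\Psi=\nabla(u-w_0)\circ(\nabla u)^{-1}$. If $y\ne\nabla u(x)$, then $x$ is on the bottom side, $u_1(x)=y_1$, and $u_2(x)=b(y_1)$ depends only on $y_1$. Locally $\Psi(y)=(y_1,2b(y_1)-y_2)$. In both of these open sets, $\Psi$ is open, discrete and orientation-reversing. The remaining points form a closed null set $Z\subset\nabla u(\R^2\setminus P)$ on which $\Psi$ is the identity. This set contains $\gamma(t)$ for small $t$.

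The fibers of $\Psi$ are countable. If $p\in\Psi(D)\setminus\Psi(\partial D)$, then there are points of $\Psi(D)\setminus Z$ arbitrarily close to $p$. Their preimages avoid $Z$, so the degree is negative. Thus $\Psi$ has the local form $\bar z^m$.

Suppose that $k$ arcs in $Z$ issue from a point and are otherwise disjoint. We claim that $k\le m+1$ at this point. The preimage of their union consists locally of $mk$ arcs, which include the $k$ given ones. As we run through these in cyclic order, their images run through the $k$ arcs in the reverse order. So it takes at least $k-1$ steps to pass from one given arc to the next. Hence $mk\ge k(k-1)$, as claimed. In particular, three such arcs cannot meet at a point of $Z\setminus\{0\}$ close to $0$.

Since crossing chords of $\partial P$ have the same gradient, we have the following property: if $\gamma(t_1)=\gamma(t_3)$ and $\gamma(t_2)=\gamma(t_4)$ with $t_1<t_2<t_3<t_4$, then all four values agree. So the complementary intervals of $\gamma^{-1}(0)$ have disjoint images. Each of them contributes an arc issuing from $0$, and thus $0$ is isolated in $\gamma^{-1}(0)$.

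Fix a small $\eps_0$ with $\gamma\ne0$ on $(0,\eps_0]$, and then $\eps$ with $\gamma(\eps_0)\notin\gamma([0,\eps])$. Suppose that $\gamma(t_1)=\gamma(t_2)$ with $0<t_1<t_2\le\eps$. Take a longest interval $[t_1',t_2']\subset[0,\eps_0]$ containing $[t_1,t_2]$ with $\gamma(t_1')=\gamma(t_2')$. Then $0<t_1'$ and $t_2'<\eps_0$. The images of $[0,t_1']$, $[t_1',t_2']$ and $[t_2',\eps_0]$ are nondegenerate, and any two meet only at $\gamma(t_1')$. This contradicts the claim. So $\gamma$ is injective on $[0,\eps]$, and similarly on $[-\eps,0]$.

Finally, let $t\ne0$ be small. By Lemma \ref{Cap}, $K(x(t))$ is not a point. If it contains $x(t')$ with $|t'|\le\eps$ and $t'\ne t$, then $tt'<0$. In that case it meets the negative $x_2$-axis, and $\psi(t)\le0$. Otherwise it contains a point $x^*$ with $x^*_2=-\eps^2/2$ and $|x_1^*|\le\eps$. Then $\gamma(t)\cdot x^*\ge0$ and $|u_1(x(t))|\le Ct^2$ give $\psi(t)\le C't^2$.
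\end{proof}

The last lemma is an instance of the length-area method for multivalent functions \cite{Ha}.

\begin{lem}\label{LengthArea}
For each $\alpha>3$ there is $\eps>0$ with the following property. Let $g$ be holomorphic in $\{r<|\zeta|<R,\ \eps<\arg\zeta<\pi-\eps\}$, and suppose that $g$ takes each real value at most once. Consider a ray with $|\arg\zeta-\pi/2|\le\eps$, and let $M$ be the maximum of $|g|$ on its part $e^\pi r\le|\zeta|\le e^{2\pi}r$. Then on this ray
$$|g(\zeta)|\le M(R/r)^\alpha\quad\text{for }e^{2\pi}r\le|\zeta|\le e^{-\pi}R .$$
\end{lem}
\begin{proof}
We work in the variable $\log\zeta$, so that the domain is a rectangle of area at most $\pi\log(R/r)$. Let $\phi=\log|g|$, and let $m\in(\log M,\phi(\zeta))$ be a regular value. Let $J_m$ be the level curve through the first point of the ray, beyond the given part, at which $\phi=m$. Either $J_m$ reaches the boundary at both ends, or it is closed and surrounds the given part, by the maximum principle. In both cases its length is at least $\pi-4\eps$.

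Along $J_m$ the argument of $g$ is monotone and passes through at most two multiples of $\pi$. So $\int_{J_m}|\nabla\phi|\le3\pi$. By the Cauchy--Schwarz inequality,
$$(\pi-4\eps)^2\le3\pi\int_{J_m}|\nabla\phi|^{-1}.$$
Integrating in $m$ and using the coarea formula gives
$$(\pi-4\eps)^2\log(|g(\zeta)|/M)\le3\pi^2\log(R/r),$$
which proves the lemma.
\end{proof}

\end{document}
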